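\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rmk}[Thm]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\bd}{\partial\Omega}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\loc}[1]{\|#1\|_{*}}

\title{The Boltzmann--Grad Limit in a Closed Vessel:\\
Uniform-in-Time Convergence and Heat-Conducting Stationary States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the stationary Boltzmann equation with diffuse reflection from the
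invariant measure of a closed system of $N$ hard spheres in three dimensions.
The spheres move deterministically, under gravity, in a bounded vessel whose
wall has an arbitrary temperature profile. The wall adsorbs each sphere that
reaches it and re-emits it with a delay and a displacement that vanish as
$N\to\infty$. If the mean free path is large enough, but fixed, the empirical
measure converges to the solution of the Boltzmann equation uniformly for all
times. The long-time and Boltzmann--Grad limits therefore commute, and the
stationary heat flux converges.

No particle leaves the system, so collision histories are infinitely long and
Lanford's series cannot be summed back to the initial time. We expand each
realization only back to the last emissions, compare these emissions with a
Poisson process, and absorb the error in a contraction property of the
collisionless gas.
\end{abstract}

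\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A gas enclosed by walls at unequal temperatures settles into a state in which
it conducts heat. At low density this state is computed from the stationary
Boltzmann equation, and such computations are among the main uses of kinetic
theory; see \cite{CIP,EM}. The rigorous derivations of the equation from
particle dynamics concern a different order of limits. They let the number $N$
of particles diverge on a restricted time interval, whereas a stationary state
is reached by letting $t\to\infty$ at fixed $N$. It is an old problem to show
that the two procedures agree.

In this work we consider the Boltzmann equation for hard spheres in a bounded
vessel $\Omega\subset\RR^3$,
\begin{equation}\label{eq:B}
 \partial_tf+v\cdot\nabla_xf+g\cdot\nabla_vf=\alpha Q(f,f),
\end{equation}
with Maxwell's condition of diffuse reflection
\begin{equation}\label{eq:BC}
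 f(t,x,v)=M_x(v)\int_{v'\cdot\nn>0}f(t,x,v')\,v'\cdot\nn\,dv',
 \qquad M_x(v)=\frac{e^{-|v|^2/2\Theta(x)}}{2\pi\Theta(x)^2},
\end{equation}
for $x\in\bd$ and $v\cdot\nn<0$. Here $\nn$ is the outer normal, $\Theta$ is the
wall temperature, $g\neq0$ is the acceleration of gravity, and $1/\alpha$ is
proportional to the mean free path.

The microscopic system consists of $N$ spheres of diameter $\eps$, with
$N\eps^2=\alpha$. Inside $\Omega$ they follow Newton's laws and collide
elastically. The wall acts as in the picture of Maxwell and Langmuir
\cite{Maxwell,Langmuir}. It adsorbs an incident sphere, holds it for a short
random time, and lets it evaporate nearby with a thermal velocity. Its
evaporation rate per unit area and its storage capacity are finite. The system
is closed, in that the same $N$ particles circulate forever.

\subsection*{Overview of the Main Results}

We first give an informal statement. The precise one is
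Theorem~\ref{thm:main}.

\begin{Thm}\label{thm:intro}
Fix the vessel, the wall temperature, $g\neq0$ and an initial density $f_0$
bounded by a Maxwellian, and let $\alpha>0$ be sufficiently small. Then the
empirical measure of the gas converges, as $N\to\infty$, to the solution of
\eqref{eq:B}--\eqref{eq:BC}, uniformly for $t\in[0,\infty)$. For each large $N$
the particle system has a unique invariant measure $\mu_N$. Under $\mu_N$ the
empirical measure converges to the stationary solution $F$ of
\eqref{eq:B}--\eqref{eq:BC} of unit mass.
\end{Thm}

The vessel need not be convex, and $\Theta$ need not be continuous or close to a
constant. The quantity of most physical interest is the heat flux. For a
measurable $\Sigma\subset\bd$, let $Nq_N(\Sigma)$ be the mean kinetic energy that
the gas delivers to $\Sigma$ per unit time under $\mu_N$, net of the energy
emitted there.

\begin{Cor}\label{cor:heat}
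Under the hypotheses of Theorem~\ref{thm:main},
\[
 \lim_{N\to\infty}q_N(\Sigma)=\int_\Sigma\int_{\RR^3}\tfrac12|v|^2\,F(x,v)\,
 v\cdot\nn\,dv\,dx .
\]
\end{Cor}

The closest earlier work is that of Caprino and Pulvirenti \cite{CP}. They proved
that the invariant measure of a one-dimensional particle model with diffusive
walls converges to the stationary solution of its Boltzmann equation, when the
mean free path is large. Caprino, Pulvirenti and Wagner \cite{CPW} treated
particle systems with stochastic, delocalized collisions.
Theorem~\ref{thm:intro} is a counterpart of these results for deterministic hard
spheres in three dimensions. For fixed $N$, stationary states of smoothly
interacting particles between thermal walls were constructed in \cite{GKI}.

For hard spheres, Lanford's theorem \cite{Lanford,CIP,GST} holds for a fraction
of the mean free time. Illner and Pulvirenti \cite{IP} obtained convergence for
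all times for a rare cloud that disperses into vacuum, and so has no nontrivial
stationary state. Deng, Hani and Ma \cite{DHM1,DHM2} removed the short time
restriction in $\RR^d$ and on the torus; see also \cite{BGSS,DJW}. The time
interval that they allow grows with $N$, but only like a power of
$\log|\log\eps|$. In domains with walls, short time results are due to Dolmaire
\cite{Dolmaire}, for specular reflection in a half-space, and to Le Bihan
\cite{LB}, for random reflections that conserve energy. The introduction of
\cite{LB} points out the importance of the stationary problem and the
obstructions created by Maxwellian walls. The stationary equation itself has
been studied extensively; see \cite{Guiraud,EGKM,Kuo,EM}.

Three hypotheses limit our result. As in \cite{CP}, $\alpha$ must be small.
Gravity may be weak but must be present, and the threshold for $\alpha$ depends
on $g$. Finally, the microscopic wall is instantaneous and pointwise only in the
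limit. We do not treat $g=0$, or a wall that returns each sphere at once from
its point of impact.

\subsection*{Methods of Analysis}

Under gravity a sphere stays in the gas for a bounded time between two visits to
the wall. If the emissions formed a given Poisson process, Lanford's series
would therefore converge at all times for small $\alpha$. In a closed vessel the
emissions are produced by earlier arrivals. They depend on the entire past,
including all of its recollisions, and nothing is known about their correlations
at the scale $\eps$.

We use only the fact that the emissions are a subset of a Poisson process, with
a random intensity $N\lambda(t,x)$ that is bounded. Let $j(t,x)$ be the mass flux
of the Boltzmann solution at the wall, and let $D$ be the mean distance between
$\lambda$ and $j$ in $L^1$, taken over the worst unit time interval. We expand
each realization of the gas in collision trees whose leaves are emissions, and
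couple these emissions with a Poisson process of intensity $Nj$. A discrepancy
between the two processes affects on average $O(\alpha)$ trees with more than one
leaf. The effect of collisions is thus the one that the Boltzmann equation
predicts, up to an error $C\alpha D+o(1)$. It follows that $w=\lambda-j$ solves
the boundary equation of a \emph{collisionless} gas of zero total mass, up to the
same error. That equation is a strict contraction, and so
\begin{equation}\label{eq:strategy}
 D\le C\alpha D+o(1).
\end{equation}
For small $\alpha$ this forces $D\to0$.

Several ingredients have precedents. The expansion for a single configuration
is a version of that of Pulvirenti and Simonella \cite{PS1}, and the passage
through the Enskog equation follows \cite{PS2}. Our bound on the expansion uses
the monotonicity of the virial, as in \cite{IP}. Doeblin conditions for a
collisionless gas appear in \cite{CPSV,Bernou}. The device of absorbing an
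approximation error in a contraction of the limit dynamics is used for invariant
measures of stochastic PDEs in \cite{HM,FGR}.

\subsection*{Manuscript Organization}

Section~\ref{sec:setting} describes the model and states the main theorem.
Section~\ref{sec:reduction} deduces \eqref{eq:strategy} from two propositions.
The first, on the collisionless gas, is proved in Section~\ref{sec:contraction},
where we also solve \eqref{eq:B}--\eqref{eq:BC}. The second, on collisions, is
proved in Section~\ref{sec:collisions}. Section~\ref{sec:heat} treats the heat
flux. The appendices contain the bounds on the expansion and the ergodic theory
at fixed $N$.

\section{Mathematical Preliminaries and Main Results}\label{sec:setting}

Throughout, $\Omega\subset\RR^3$ is a bounded domain with connected $C^2$
boundary, $g\in\RR^3\setminus\{0\}$, and $\Theta$ is measurable and bounded above
and below by positive constants. We choose the origin so that $g\cdot x\ge1$ on
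$\overline\Omega$. We write $z=(x,v)$ and $\jv=1+|v|$. Surface measure on $\bd$ is
denoted by $dx$, and
\[
 \Gamma_\pm=\{(x,v)\in\bd\times\RR^3:\pm v\cdot\nn>0\},\qquad
 d\sigma=|v\cdot\nn|\,dx\,dv .
\]
Fix $0<\beta\le1/\sup\Theta$ and set
\[
 e(z)=\tfrac12|v|^2+\max_{y\in\overline\Omega}g\cdot y-g\cdot x,\qquad
 G=e^{-\beta e},\qquad \|h\|_G=\operatorname{ess\,sup}|h|/G .
\]
Then $M_x\le CG$. We fix a probability density $f_0$ on $\Omega\times\RR^3$ with
$\|f_0\|_G<\infty$. Constants $C$ may depend on these data and on the parameter
$\Lambda$ introduced below, but not on $N$, $t$ or $\alpha$. The symbol $o(1)$
refers to $N\to\infty$ and is uniform in time.

\subsection{The Kinetic Problem}

A \emph{flight} is an arc of $\dot x=v$, $\dot v=g$ inside $\Omega$. It lasts at
most $T_g=(8\operatorname{diam}\Omega/|g|)^{1/2}$, so its velocity changes by at
most $|g|T_g$. Its displacement is at most $\operatorname{diam}\Omega$. Hence
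\begin{equation}\label{eq:flight}
 \int\jv\,ds\le C\quad\text{along every flight}.
\end{equation}
For $0\le\eps\le1$, with functions extended by zero outside $\Omega$, put
\[
 Q_\eps(f,\tilde f)(x,v)=\iint_{\RR^3\times S^2}((v-v_*)\cdot\omega)_+
 \big[f(x,v')\tilde f(x-\eps\omega,v_*')-f(x,v)\tilde f(x+\eps\omega,v_*)\big]
 \,dv_*\,d\omega ,
\]
where $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. The Boltzmann operator
is $Q=Q_0$.

For a function $j$ on $\RR\times\bd$ and a function $h$ on $\Omega\times\RR^3$, let
$S[j,h]$ be the solution of the free transport equation, with absorption on
$\Gamma_+$, that is generated by the inflow $jM_x$ on $\Gamma_-$ and by the mass
$h$ inserted at time $0$. Let $Tq(t,z)$ be the integral of $q$ along the flight
that ends at $(t,z)$. Both are defined on $\Omega\times\RR^3$ and on $\Gamma_+$,
and $\|\cdot\|_G$ is taken over both sets and all times. Let
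$Jf=\int_{v\cdot\nn>0}f\,v\cdot\nn\,dv$ be the outgoing flux. A \emph{mild
solution} of \eqref{eq:B}--\eqref{eq:BC} with datum $f_0$ is a function that
vanishes for $t<0$ and satisfies
\[
 f=S[Jf,f_0]+\alpha TQ(f,f).
\]
A \emph{stationary solution} is a time-independent $F$ with
$F=S[JF,0]+\alpha TQ(F,F)$.

For a possibly random function $q$ of time with values in an $L^1$ space, we use
\[
 [q]_t=\E\int_{-\infty}^te^{-\gamma(t-s)}\|q(s)\|_{L^1}\,ds,\qquad
 \loc{q}=\sup_{t\in\RR}\E\int_t^{t+1}\|q(s)\|_{L^1}\,ds .
\]
The rate $\gamma\in(0,1]$ is fixed in Proposition~\ref{prop:contraction}. The norm
$\loc{q}$ is equivalent to $\sup_t[q]_t$, and it extends to measures through the
total variation.

Conservation of $e$ in flights and collisions, together with \eqref{eq:flight},
gives
\begin{gather}
 \|S[j,h]\|_G\le C(\|j\|_\infty+\|h\|_G),\qquad
 \|TQ_\eps(f,\tilde f)\|_G\le C\|f\|_G\|\tilde f\|_G,\label{eq:Linf}\\
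 \|Q_\eps(f,\tilde f)\|_{L^1}+\|Q_\eps(\tilde f,f)\|_{L^1}
 \le C\|\jv f\|_{L^1}\|\tilde f\|_G .\label{eq:L1}
\end{gather}
These bounds hold for the gain and loss terms separately. Following mass forward
along flights, we also find that $f=S[j,h]+Tq$ satisfies
\begin{equation}\label{eq:transport}
 \|f(t)\|_{L^1}+[\jv f]_t+[f|_{\Gamma_+}]_t
 \le C\big([j]_t+e^{-\gamma t}\|h\|_{L^1}+[q]_t\big).
\end{equation}

\subsection{The Particle System}

The centers of the spheres move in $\Omega$ with acceleration $g$. Two spheres
collide elastically when their centers are at distance $\eps$. The wall is
partitioned into measurable cells $c$ of area $|c|$, and each particle is either
in the gas or stored in a cell. Let $N_c$ be the number stored in $c$. Put
$L=2/|\bd|$, and call $c$ \emph{full} if $N_c=\lfloor LN|c|\rfloor$. Given a
residence time $\tau>0$ and a saturation flux $\Lambda>0$, the wall acts as
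follows.
\begin{itemize}
\item[(W1)] A sphere whose center reaches $c$ is stored in $c$. If $c$ is full,
it is transferred to the nearest cell that is not full.
\item[(W2)] The cell $c$ attempts an emission at rate
$\min(N_c/\tau,\,\Lambda N|c|)$. The position $x$ is uniform in $c$, and the
velocity has law $M_x(v)|v\cdot\nn|\,dv$ on $\{v\cdot\nn<0\}$.
\item[(W3)] An attempt that would create an overlap is cancelled.
\end{itemize}
The number $\Lambda$ is fixed. The diameter, the cells and $\tau$ depend on $N$,
and we assume
\begin{equation}\label{eq:scaling}
 N\eps^2=\alpha,\qquad \tau\to0,\qquad \max_c\operatorname{diam}c\to0,\qquad
 N\tau\min_c|c|\to\infty .
\end{equation}
For example, $\tau$ and the cell diameters may all be of order $N^{-1/4}$. For
large $N$ the total capacity of the wall exceeds $N$, so (W1) makes sense.

Initially we draw $N$ independent samples from $f_0$. Those within distance
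$\eps$ of another sample are stored in cells that are not full, in any manner,
and the others form the gas. The empirical measure is
$\pi_N(t)=N^{-1}\sum\delta_{z_i(t)}$, where the sum runs over the gas.

Call a state \emph{regular} if the process started from it is almost surely
defined for all times. The following is proved in Appendix~\ref{app:ergodic}.

\begin{Prop}\label{prop:ergodic}
Let $N$ be large. Almost every state is regular. There is a unique invariant
probability measure $\mu_N$ on the regular states, and from every regular state
the law of the process converges to $\mu_N$ in total variation.
\end{Prop}

\subsection{Statement of the Main Results}

\begin{Thm}\label{thm:main}
There is $\Lambda_0$ such that for every $\Lambda\ge\Lambda_0$ there are
$A,\alpha_0>0$ for which the following holds when $0<\alpha\le\alpha_0$.
\begin{itemize}
\item[(i)] There is a unique mild solution $f$ with datum $f_0$ and
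$\|f\|_G\le A$. There is a unique stationary solution $F$ of unit mass with
$\|F\|_G\le A$. Both are nonnegative, $f(t)$ has unit mass for $t\ge0$,
$Jf\le\Lambda$, and $\|f(t)-F\|_{L^1}\le Ce^{-\gamma t}$.
\item[(ii)] In the limit \eqref{eq:scaling},
\[
 \sup_{t\ge0}\ \sup_{|\varphi|\le1}\
 \E\,\big|\langle\pi_N(t)-f(t),\varphi\rangle\big|\longrightarrow0 ,
\]
where $\varphi$ ranges over measurable functions on $\Omega\times\RR^3$.
\item[(iii)] In the same limit,
$\displaystyle\sup_{|\varphi|\le1}\int|\langle\pi_N-F,\varphi\rangle|\,d\mu_N\to0$.
\end{itemize}
\end{Thm}

\begin{Rmk}
By (iii), the one-particle density under $\mu_N$ converges to $F$ in $L^1$, and the
law of $k$ randomly chosen particles converges weakly to $F^{\otimes k}$. Taking
$\varphi=1$ shows that the fraction of stored particles vanishes. The limit does
not depend on $\tau$ or on the cells. The proof applies to any rule for choosing
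the receiving cell in (W1).
\end{Rmk}

\section{Reduction to a Collisionless Problem}\label{sec:reduction}

In this section we prove parts (ii) and (iii) of Theorem~\ref{thm:main}, assuming
part (i) and the two propositions below. Define
\[
 \KK w=JS[w,0],\qquad \PP w(t)=\int S[w,0](t)\,dz,\qquad a=JS[0,f_0].
\]
In the absence of collisions, $\KK w$ and $\PP w$ are the outgoing flux and the
mass produced by the incoming flux $w$.

\begin{Prop}\label{prop:contraction}
\begin{itemize}
\item[(i)] There is $\gamma\in(0,1]$ such that, for all $t$ and every bounded,
possibly random, function $w$ on $\RR\times\bd$,
\[
 [w]_t\le C\big([w-\KK w]_t+[\PP w]_t\big).
\]
\item[(ii)] There are $\Lambda_0\ge2$ and $C_1,s_1,m_1>0$ such that, if
$\Lambda\ge\Lambda_0$ and $0\le\lambda\le\Lambda$, then
\[
 (\KK\lambda+a)(t,x)\le\Lambda-2+C_1\sum_{i=0}^{m_1}\big(\PP\lambda(t-is_1)-2\big)_+ .
\]
\end{itemize}
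\end{Prop}

For $x\in c$ and $t\ge0$ set
\[
 u(t,x)=\frac{N_c(t)}{N\tau|c|},\qquad \lambda=\min(u,\Lambda),
\]
and let all quantities vanish for $t<0$. Attempted emissions have intensity
$N\lambda M_x\,dt\,d\sigma$. With $f$ as in Theorem~\ref{thm:main}(i), put
\[
 j=Jf,\qquad w=\lambda-j,\qquad D=\loc{w}\le\Lambda|\bd| .
\]
We use three random measures on $\RR\times\bd$, each giving mass $1/N$ to an event.
The measure $\mathfrak a$ counts arrivals at the wall, and $\mathfrak e$ counts
attempted emissions. The measure $\mathfrak b$ counts cancelled attempts and, at
time $0$, the particles stored initially. For a measure $\rho$ on $\RR\times\bd$
and $x\in c$, define the local average
\[
 R\rho(t,x)=\frac1{\tau|c|}\int_{(-\infty,t]\times c}e^{-(t-s)/\tau}\,\rho(ds\,dy).
\]
It satisfies $\loc{R\rho}\le\loc{\rho}$.

\begin{Prop}\label{prop:micro}
For small $\alpha$ we have $\loc{\mathfrak b}=o(1)$ and
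\begin{gather}
 \sup_t\sup_{|\varphi|\le1}\E\big|\langle\pi_N(t)-f(t)-S[w,0](t),\varphi\rangle\big|
 \le C\alpha D+o(1),\label{eq:bulk}\\
 \loc{R\mathfrak a-j-\KK w}\le C\alpha D+o(1).\label{eq:arrivals}
\end{gather}
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and (iii)]
In this proof $\mathfrak d$ denotes any quantity bounded by $C\alpha D+o(1)$.

\emph{Step 1: conservation of particles.} The stored fraction is $\tau\int u\,dx$.
Thus $\langle\pi_N(t),1\rangle+\tau\int u\,dx=\int f(t)\,dz$ for all $t$, and
\eqref{eq:bulk} with $\varphi=1$ gives
\begin{equation}\label{eq:mass}
 \Big\|\PP w+\tau\int u\,dx\Big\|_*\le\mathfrak d .
\end{equation}
By \eqref{eq:Linf}, $\PP j\le1+C\alpha\le2$. Since $u\ge0$, it follows that
$\loc{(\PP\lambda-2)_+}\le\mathfrak d$.

\emph{Step 2: the wall without saturation.} Put
$\bar u=R(\mathfrak a+\mathfrak b-\mathfrak e+\lambda)$. The compensator of
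$\mathfrak e$ is $\lambda\,dt\,dx$, so
$\E|R(\mathfrak e-\lambda)(t,x)|^2\le\Lambda/(N\tau|c|)$. By \eqref{eq:scaling} and
Proposition~\ref{prop:micro},
\begin{equation}\label{eq:ubar}
 \loc{\bar u-j-\KK w}\le\mathfrak d .
\end{equation}
In particular $\loc{\bar u}\le C$. We have $j+\KK w=\KK\lambda+a+\alpha JTQ(f,f)$, and
the last term is at most $1$ for small $\alpha$. Step 1 and
Proposition~\ref{prop:contraction}(ii) therefore give
\begin{equation}\label{eq:zeta}
 \loc{\zeta}\le\mathfrak d,\qquad\text{where }\zeta=(\bar u-\Lambda+1)_+ .
\end{equation}

\emph{Step 3: saturation is negligible.} Let $y=u-\bar u$ and $Y=\tau\int|y|\,dx$.
Arrivals, attempts and initial storage change $u$ and $\bar u$ by the same
amount. Hence $y(0)=0$, the function $y$ jumps only at transfers out of full cells,
and between transfers
\[
 \tau\,\partial_ty=-(\lambda-\bar u),\qquad \lambda-\bar u=\min(y,\Lambda-\bar u).
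\]
Considering the two signs of $y$ separately, and using $\tau u\le L$, we get
\begin{gather*}
 \operatorname{sign}(y)(\lambda-\bar u)\ge|\lambda-\bar u|-2\zeta,\qquad
 |\lambda-\bar u|\ge\min(|y|,1)-\zeta,\\
 \tau|y|\le L\min(|y|,1)+\tau+\tau|\bar u| .
\end{gather*}
A transfer out of $c$ does not increase $Y$ if $y\ge(N\tau|c|)^{-1}$ in $c$ just
before it. Otherwise it increases $Y$ by at most $2/N$, and just before the
arrival we have $\bar u\ge L/\tau-2(N\tau|c|)^{-1}\ge\Lambda$ in $c$, for large
$N$. Let $\mathfrak z$ give mass $1/N$ to each time at which a sphere arrives at a
cell where $\bar u\ge\Lambda$. We obtain
\begin{equation}\label{eq:Y}
 dY+\frac{Y}{2L}\,dt+\frac12\int|\lambda-\bar u|\,dx\,dt
 \le C\int(\zeta+\tau+\tau|\bar u|)\,dx\,dt+2\,d\mathfrak z .
\end{equation}
To bound $\mathfrak z$, consider $Z=\tau\int(\bar u-\Lambda)_+dx$. Each arrival
counted by $\mathfrak z$ raises $Z$ by $1/N$. Only cells with $\bar u>\Lambda$ can
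lower $Z$. Such a cell does so through its drift, at rate $|c|(\bar u-\lambda)$, and
through attempts, at mean rate at most $|c|\lambda$. The total is at most
$|c|\bar u\le|c|\Lambda\zeta$. Hence
\[
 \E\,\mathfrak z([t,t'])\le\E Z(t')+\Lambda\,\E\int_t^{t'}\!\!\int\zeta\,dx\,ds .
\]
Averaging over $t'\in[t+1,t+2]$ gives
$\loc{\mathfrak z}\le\tau\loc{\bar u}+2\Lambda\loc{\zeta}\le\mathfrak d$. Now
Gronwall's inequality in \eqref{eq:Y} yields
\begin{equation}\label{eq:nosat}
 \sup_t\E Y(t)+\loc{\lambda-\bar u}\le\mathfrak d .
\end{equation}

\emph{Step 4: conclusion.} By \eqref{eq:ubar} and \eqref{eq:nosat},
$\loc{w-\KK w}\le\mathfrak d$. Since $\tau\int u\le Y+\tau\int|\bar u|$,
\eqref{eq:mass} gives $\loc{\PP w}\le\mathfrak d$.
Proposition~\ref{prop:contraction}(i) now implies \eqref{eq:strategy}, and so
$D\to0$ when $C\alpha\le1/2$. Part (ii) follows from \eqref{eq:bulk} and
\eqref{eq:transport}. To get (iii), let $t\to\infty$ in (ii) at fixed $N$, using
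Proposition~\ref{prop:ergodic} and part (i).
\end{proof}

\section{Contraction for the Limit System}\label{sec:contraction}

\subsection{The Collisionless Gas}

The parabola that goes from $y$ to $x$ in time $s$ has initial velocity
$v_0=(x-y)/s-gs/2$ and final velocity $v_1=v_0+gs$. For $x,y\in\bd$ we have
$dv_0=s^{-3}|v_1\cdot\nn(x)|\,dx\,ds$ and $dv_1=s^{-3}|v_0\cdot\nn(y)|\,dy\,ds$.
Hence
\[
 \KK w(t,x)=\iint K(x,y,s)\,w(t-s,y)\,dy\,ds,\qquad
 \PP w(t)=\iint p(y,s)\,w(t-s,y)\,dy\,ds .
\]
Here $K=s^{-3}M_y(v_0)|v_0\cdot\nn(y)||v_1\cdot\nn(x)|$ if the open arc lies in
$\Omega$, and $K=0$ otherwise. For a particle emitted at $y$, $K(\cdot,y,\cdot)$ is
the probability density of the landing point and the flight time, and $p(y,s)$ is
the probability that the flight lasts longer than $s$. Both kernels vanish for
$s\notin[0,T_g]$, and $K\le Cs^{-3}$.

By the interior ball condition, a flight that starts or ends at
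$(x,v)\in\Gamma_\mp$ lasts at least $|v\cdot\nn|/(C\jv^2)$. Dominated convergence
gives some $s_1>0$ with
\begin{equation}\label{eq:short}
 p\ge\tfrac12\ \text{ for }0\le s\le s_1,\qquad\text{and}\qquad
 \lim_{s_0\to0}\ \sup_x\int_0^{s_0}\!\!\int K(x,y,s)\,dy\,ds=0 .
\end{equation}

\begin{Lem}\label{lem:doeblin}
There are $m\ge1$ and $s_2,\kappa>0$ such that the kernel $K^{(m)}$ of $\KK^m$
satisfies $K^{(m)}(x,y,s)\ge\kappa$ for all $x,y\in\bd$ and $s\in[s_2,s_2+T_g]$.
\end{Lem}

\begin{proof}
By Sard's theorem, every $x\in\bd$ is joined to some $y\in\bd$ by a segment whose
interior lies in $\Omega$ and which is transversal to $\bd$ at both ends. For small
$s$, the parabolic arcs of duration $s$ between points near $x$ and points near
$y$ are $C^1$-close to this segment. By compactness there are $s_*>0$, a finite
open cover $(U_i)$ of $\bd$ and nonempty open sets $V_i\subset\bd$ such that
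$K(x,y,s)$ and $K(y,x,s)$ have a positive lower bound on
$U_i\times V_i\times[s_*,2s_*]$. So $K^{(2)}$ has a positive lower bound on
$U_i\times U_i\times I$, where $I=[5s_*/2,7s_*/2]$.

Since $\bd$ is connected, for large $\ell$ any two points are linked by a chain of
exactly $\ell$ sets $U_i$, with repetitions allowed, in which consecutive sets
meet. Therefore $K^{(2\ell)}(x,y,s)\ge\kappa_\ell\mathbf 1_I^{*\ell}(s)$ with
$\kappa_\ell>0$. The right side is continuous and positive on an open interval of
length $\ell s_*$. Take $\ell s_*>T_g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contraction}]
(i) By Lemma~\ref{lem:doeblin} the kernel
$\tilde K=K^{(m)}(x,y,s)-\kappa p(y,s-s_2)$ is nonnegative. It vanishes for
$s>mT_g$, and by \eqref{eq:short}
\[
 \iint\tilde K\,dx\,ds\le1-\kappa|\bd|s_1/2=:\vartheta<1 .
\]
The associated operator thus satisfies
$[\tilde\KK w]_t\le\vartheta e^{\gamma mT_g}[w]_t$. Likewise
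$[\KK w]_t\le e^{\gamma T_g}[w]_t$. Choose $\gamma$ with
$\vartheta e^{\gamma mT_g}<1$. The claim follows from the identity
\[
 w=\tilde\KK w+\kappa\,\PP w(\cdot-s_2)+\sum_{i<m}\KK^i(w-\KK w).
\]

(ii) Choose $s_0$ so that the supremum in \eqref{eq:short} is at most $1/2$, and
let $m_1=\lceil T_g/s_1\rceil$. For $0\le\lambda\le\Lambda$,
\[
 \KK\lambda(t,x)\le\frac\Lambda2+Cs_0^{-3}\int_{t-T_g}^t\|\lambda(s)\|_{L^1}ds
 \le\frac\Lambda2+C_1\sum_{i=0}^{m_1}\PP\lambda(t-is_1),
\]
where $C_1$ does not depend on $\Lambda$. It suffices to take
$\Lambda_0/2\ge2+2C_1(m_1+1)+\|a\|_\infty$.
\end{proof}

\subsection{The Boltzmann Equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
\emph{Existence.} Consider functions $0\le j\le\Lambda$ that vanish for $t<0$, and
let $A$ be twice the supremum of $\|S[j,f_0]\|_G$ over them. For small $\alpha$,
\eqref{eq:Linf} and the contraction principle give a unique solution $f[j]$ of
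\[
 f=S[j,f_0]+\alpha TQ(f,f),\qquad\|f\|_G\le A .
\]
It is nonnegative. Indeed, the equation with $|f|$ in place of $f$ in the gain
term also has a solution in this ball. That solution is nonnegative, by
integration along flights, so it equals $f[j]$.

The map $j\mapsto\min(Jf[j],\Lambda)$ is a contraction for the norm
$\sup e^{-rt}|j|$ when $r$ is large. In fact the norm of $\KK$ tends to $0$ as
$r\to\infty$ by \eqref{eq:short}, and the collision term has Lipschitz constant
$C\alpha$ because $S$ and $T$ only involve earlier times. Let $j$ be the fixed
point and $f=f[j]$. Since $\int Q(f,f)\,dv=0$,
\begin{equation}\label{eq:balance}
 \int f(t)\,dz=1+\int_0^t\!\!\int(j-Jf)\,dx\,ds\le1 .
\end{equation}
Hence $\PP j\le1+C\alpha\le2$, and Proposition~\ref{prop:contraction}(ii) gives
$Jf\le\Lambda-2+C\alpha<\Lambda$. So $j=Jf$, and $f$ is a mild solution. By the
identity in \eqref{eq:balance}, every mild solution conserves mass.

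\emph{Stability.} Let $f,\tilde f$ be mild solutions of unit mass and of norm at
most $A$. Let $h$ be the difference of their data, $w=J(f-\tilde f)$ and
$q=Q(f,f)-Q(\tilde f,\tilde f)$. Then
\[
 w-\KK w=J\big(S[0,h]+\alpha Tq\big),\qquad
 \PP w=-\int\big(S[0,h]+\alpha Tq\big)\,dz .
\]
Proposition~\ref{prop:contraction}(i) and \eqref{eq:transport} give
$[w]_t\le C(e^{-\gamma t}\|h\|_{L^1}+\alpha[q]_t)$. By \eqref{eq:L1},
$[q]_t\le C[\jv(f-\tilde f)]_t$. Using \eqref{eq:transport} again, we obtain for
small $\alpha$
\begin{equation}\label{eq:stab}
 \|(f-\tilde f)(t)\|_{L^1}+[\jv(f-\tilde f)]_t+[(f-\tilde f)|_{\Gamma_+}]_t
 \le Ce^{-\gamma t}\|h\|_{L^1}.
\end{equation}
This proves both uniqueness statements. Applied to $f$ and its time translates,
it shows that $f$ converges, at rate $e^{-\gamma t}$ and in the norms of
\eqref{eq:stab}, to a time-independent limit $F$. By \eqref{eq:L1} and
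\eqref{eq:transport} we can pass to the limit in the equation, so $F$ is a
stationary solution.
\end{proof}

We record two consequences. Let $f_\eps$ be the solution with
$\|f_\eps\|_G\le A$ of the Enskog equation with inflow $j=Jf$,
\[
 f_\eps=S[j,f_0]+\alpha TQ_\eps(f_\eps,f_\eps).
\]
By \eqref{eq:Linf} it is the sum of the geometrically convergent series
\begin{equation}\label{eq:wild}
 f_\eps=\sum_{n\ge1}f^n_\eps,\qquad f^1_\eps=S[j,f_0],\qquad
 f^n_\eps=\alpha\sum_{k=1}^{n-1}TQ_\eps(f^k_\eps,f^{n-k}_\eps).
\end{equation}

\begin{Lem}\label{lem:approx}
\begin{itemize}
\item[(i)] For each $\delta>0$ there is a uniformly continuous function
$0\le\hat\jmath\le\Lambda$ with $\loc{j-\hat\jmath}\le\delta$. Moreover
$\loc{(R-I)(j+\KK w)}\to0$ as $N\to\infty$, uniformly over $|w|\le\Lambda$.
\item[(ii)] As $\eps\to0$,
$\ \sup_t\|(f_\eps-f)(t)\|_{L^1}+\loc{(f_\eps-f)|_{\Gamma_+}}\to0$.
\end{itemize}
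\end{Lem}

\begin{proof}
(i) Approximate $j$ in $L^1$ on a bounded time interval. At later times
approximate $JF$ instead, using \eqref{eq:stab}. Similarly, approximate $K$ in
$L^1(\bd\times\bd\times\RR)$ by a continuous kernel of compact support. Then
$j+\KK w$ is close in $\loc{\cdot}$ to a bounded function whose modulus of
continuity does not depend on $w$. On such functions $R\to I$ uniformly.

(ii) By \eqref{eq:L1} and \eqref{eq:transport}, for small $\alpha$ the left side is
at most
\[
 C\loc{Q_\eps(f,f)-Q(f,f)}\le C\sup_{|y|\le\eps}\loc{\jv(f(\cdot,\cdot+y,\cdot)-f)} .
\]
Translations are continuous in $L^1$. The continuity is uniform in time because
$f$ converges to $F$.
\end{proof}

\section{Asymptotics of the Collision Expansion}\label{sec:collisions}

In this section we prove Proposition~\ref{prop:micro}. We use two facts about a
Poisson process $\Pi$ with intensity $\nu$; see \cite[Theorems 4.4 and 18.7]{LP}.
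The Mecke formula states that, for $H\ge0$,
\[
 \E\sum_{\xi_1,\dots,\xi_n\in\Pi\text{ distinct}}H(\xi_1,\dots,\xi_n;\Pi)
 =\int\E H(\xi_1,\dots,\xi_n;\Pi\cup\{\xi_1,\dots,\xi_n\})\,d\nu^{\otimes n}.
\]
The Poincar\'e inequality states that, for square integrable $X$,
\[
 \operatorname{Var}X(\Pi)\le\int\E|X(\Pi\cup\{\xi\})-X(\Pi)|^2\,d\nu(\xi).
\]

\subsection{Preliminaries: Sources, Diagrams and Trees}

A \emph{source} is a point $\xi=(t_\xi,x,v)$ of $(0,\infty)\times\Gamma_-$ or of
$\{0\}\times\Omega\times\RR^3$, with a mark $\theta$. Let $\Pi$ be the Poisson
process of sources with intensity
\[
 NM_x(v)\,dt\,d\sigma\,d\theta\quad(0\le\theta\le\Lambda),\qquad\text{respectively}\qquad
 Nf_0(z)\,dz\,d\theta\quad(0\le\theta\le2).
\]
We build the particle system from $\Pi$. The attempted emissions are the boundary
sources with $\theta\le\lambda(t-,x)$. The initial samples are the $N$ sources at
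time $0$ with the smallest marks. If there are fewer than $N$ such sources, we
store the missing particles in the wall. This changes the law by $e^{-N/C}$ in
total variation, which does not affect Theorem~\ref{thm:main}. We work with this
version of the process, both here and in Section~\ref{sec:reduction}.

We use three subsets of $\Pi$.
\begin{itemize}
\item $\eta$ consists of the sources that actually enter the gas.
\item $\eta'$ consists of the attempts and of the initial sources with $\theta\le1$.
\item $\Pi^\circ$ consists of the boundary sources with $\theta\le j(t,x)$ and of
the initial sources with $\theta\le1$. It is a Poisson process.
\end{itemize}

A \emph{window} is a set $\{t\}\times\Omega\times\RR^3$, with the measure $dz$, or a
set $[t,t+1]\times\Gamma_+$, with the measure $dt\,d\sigma$. All estimates below
are uniform in the window. Let $\mathfrak m$ be the counting measure of the states
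of the gas particles in the first case, and of the absorption events in the
second.

A \emph{diagram} with $n$ leaves consists of distinct sources $\xi_1,\dots,\xi_n$,
times $t_n<\dots<t_2$ and signs $\varsigma_2,\dots,\varsigma_n$ for which the
following evolution takes place. Particle $i$ enters at $\xi_i$, without
overlapping another particle. The $n$ particles move as hard spheres, alone in
the vessel, and disappear at the wall. At time $t_k$, particle $k$ hits a particle
of smaller index and is deleted. Its partner takes the post-collisional velocity
if $\varsigma_k=+$, and keeps its velocity if $\varsigma_k=-$. The sign of the
diagram is $\prod\varsigma_k$. Its \emph{root} is the point, if there is one, at
which particle $1$ meets the window after the last deletion. For $P\subset\Pi$, let
$\DD_n(P)$ be the signed counting measure of the roots of the diagrams with $n$
leaves in $P$. Let $|\DD_n|(P)$ be the same count without signs. By
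Appendix~\ref{app:ergodic}, all evolutions considered here are almost surely well
defined.

\begin{Lem}\label{lem:expansion}
Almost surely, $\mathfrak m=\sum_{n\ge1}\DD_n(\eta)$ on every window.
\end{Lem}

\begin{proof}
Let $t^*$ be the last time of the window. For $s\le t^*$, define $\DD_n^s$ like
$\DD_n(\eta)$, with two changes. Up to time $s$ the $n$ particles follow their true
trajectories in the gas, and for $n\ge2$ we require $t_n>s$. Then
$\DD^s_n=\DD_n(\eta)$ for $s<0$. At the other end, $\DD_1^{t^*}=\mathfrak m$ and
$\DD^{t^*}_n=0$ for $n\ge2$.

As $s$ increases, the contribution of a tuple $(\xi_1,\dots,\xi_n)$ changes only at
true collisions of two kinds.

(a) A particle of the tuple hits a particle outside it. The jump is the
contribution computed from the post-collisional velocity minus the contribution
computed from the pre-collisional one. Let $\mathcal J_{n+1}$ be the sum of these
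jumps over all $n$-tuples and all times.

(b) We have $n\ge2$, and particle $n$ hits one of the first $n-1$ particles. The
terms with $t_n=s$ are then lost. Their signed sum is exactly the jump of kind (a)
for the tuple $(\xi_1,\dots,\xi_{n-1})$. So these losses add up to $\mathcal J_n$.

Thus $\mathfrak m=\DD_1(\eta)+\mathcal J_2$, and
$\mathcal J_n=\DD_n(\eta)+\mathcal J_{n+1}$ for $n\ge2$. Only finitely many sources
precede $t^*$, so $\mathcal J_n=0$ for large $n$.
\end{proof}

\emph{Trees} are obtained by ignoring all interactions other than the deletions.
A tree with one leaf is a source, and its \emph{path} is the flight that starts
there and ends at the wall. Suppose that $H$ and $\tilde H$ are trees with disjoint
sets of leaves, and that their paths approach to distance $\eps$ at time $s$. Then
$(H,\tilde H,+)$ and $(H,\tilde H,-)$ are trees. The path of the first is the flight
that starts at time $s$ from the post-collisional state of the path of $H$. The
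path of the second is the part of the path of $H$ after time $s$. Signs multiply,
and the root is the point where the path meets the window. This defines
$\TT_n(P)$ and $|\TT_n|(P)$. Note that $\TT_1=\DD_1$. The root of a tree with $n$
leaves occurs at most $nT_g$ after each of its leaves.

The next lemma is proved in Appendix~\ref{app:lanford}.

\begin{Lem}\label{lem:lanford}
The measure $\E|\DD_n|(\Pi)$ has density at most $CN(C\alpha)^{n-1}G^{1/4}$. For fixed
$n$ and any random $P\subset\Pi$, the expected total variation of
$\DD_n(P)-\TT_n(P)$ on a window is $o(N)$.
\end{Lem}

For a source $\xi$, let $I_n(\xi)$ be the number of trees with $n$ leaves in
$\Pi\cup\{\xi\}$ that have $\xi$ as a leaf.

\begin{Lem}\label{lem:trees}
\begin{itemize}
\item[(i)] The measure $\E\TT_n(\Pi^\circ)$ has density $Nf^n_\eps$, and
$\E|\TT_n|(\Pi)$ has density at most $CN(C\alpha)^{n-1}G$.
\item[(ii)] For every $\xi$, we have $\E I_n(\xi)\le(C\alpha)^{n-1}$ and
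$\E I_n(\xi)^2\le C_n$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) By the Mecke formula, pairs of trees with disjoint leaves have product
intensity. The flux of pairs through the contact surface is
$\eps^2((v-v_*)\cdot\omega)_+\,d\omega\,dv_*$. Since $N\eps^2=\alpha$, the densities
divided by $N$ satisfy the recursion \eqref{eq:wild}. For $|\TT_n|(\Pi)$ the loss
term has the opposite sign, and the data are $(\Lambda\mathbf 1_{t>0},2f_0)$. The
bound follows from \eqref{eq:Linf}, because the number of binary trees with $n$
leaves is at most $4^n$.

(ii) Fix any flight. By (i) and \eqref{eq:flight}, the expected number of trees
with $k$ leaves in $\Pi$ whose paths come into contact with this flight is at most
$(C_0\alpha)^k$. The constant $C_0$ does not depend on the flight. Let
$a_n=\sup_\xi\E I_n(\xi)$. Splitting a tree into its two subtrees and using the
Mecke formula, we get
\[
 a_1=1,\qquad a_n\le4\sum_{k=1}^{n-1}(C_0\alpha)^ka_{n-k}.
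\]
Hence $a_n\le(5C_0\alpha)^{n-1}$.

Now let $B$ be any fixed set of at most $n$ sources. Let $b_k$ be the supremum over
$B$ of the expected number of trees with $k$ leaves in $\Pi\cup B$, at least one of
which is in $B$. Two flights come into contact at most once, because their relative
motion is rectilinear. Distinguishing whether both subtrees or only one has a leaf
in $B$, we get
\[
 b_1\le n,\qquad b_k\le\sum_{i=1}^{k-1}\big(2b_i+4(C_0\alpha)^i\big)b_{k-i}.
\]
So $b_n\le C_n$. Write $I_n(\xi)^2$ as a sum over a first tree of $I_n(\xi)$, and
apply the Mecke formula to the leaves of that tree. This gives
$\E I_n(\xi)^2\le a_nb_n$.
\end{proof}

\subsection{Replacing the Emissions by a Poisson Process}

We first dispose of the sources in $\eta\triangle\eta'$. By
Lemmas~\ref{lem:expansion} and \ref{lem:lanford}, for small $\alpha$,
\begin{equation}\label{eq:density}
 \E\,\mathfrak m\ \text{ has density at most }\ CNG^{1/4}.
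\end{equation}
The mean number of spheres within distance $\eps$ of the wall is thus $O(N\eps)$.
Each of them blocks an area $O(\eps^2)$, so attempts are cancelled at mean rate
$O(N^2\eps^3)=O(N\eps)$. The mean number of overlapping pairs of initial sources is
also $O(N\eps)$. The number of initial sources with $\theta\le1$ differs from $N$ by
$O(N^{1/2})$ on average. Therefore
\begin{equation}\label{eq:few}
 \loc{\mathfrak b}=o(1),\qquad
 \E\,\#\{\xi\in\eta\triangle\eta':t_\xi\in[t,t+1]\}=o(N).
\end{equation}

The next lemma is the main step. The set $\eta\triangle\Pi^\circ$ is correlated
with the numbers $I_n(\xi)$ in a way that we do not know. We get around this by
covering it with deterministic boxes, on almost all of which a law of large
numbers holds.

\begin{Lem}\label{lem:mismatch}
For fixed $n$,
\[
 \E\sum_{\xi\in\eta\triangle\Pi^\circ,\ t_\xi\in[t,t+1]}I_n(\xi)
 \le N(C\alpha)^{n-1}D+o(N).
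\]
\end{Lem}

\begin{proof}
The sum of $I_n(\xi)^2$ over the sources of $\Pi$ in $[t,t+1]$ has mean at most
$C_nN$. By \eqref{eq:few} and the Cauchy--Schwarz inequality, the sources in
$\eta\triangle\eta'$ contribute $o(N)$. What remains are the boundary sources whose
mark lies between $\lambda(t_\xi-,x)$ and $j(t_\xi,x)$. We may assume $t\ge0$.

Fix $\delta\in(0,1)$ and take $\hat\jmath$ from Lemma~\ref{lem:approx}. By the Mecke
formula, the sources with mark between $j$ and $\hat\jmath$ contribute at most
$N(C\alpha)^{n-1}\delta$. So we may replace $j$ by $\hat\jmath$.

Partition $[t,t+1]\times\bd\times[0,\Lambda]$ into boxes $B=U\times c\times V$, where
$U$ and $V$ are intervals of lengths comparable to $\delta\tau$ and $\delta$. Let
$X_B$ be the sum of $I_n(\xi)$ over the sources of $\Pi$ with
$(t_\xi,x,\theta)\in B$. By Lemma~\ref{lem:trees},
\begin{equation}\label{eq:boxmean}
 \E X_B\le N(C\alpha)^{n-1}|B| .
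\end{equation}
Adding a source $\xi$ to $\Pi$ increases each $X_B$, and it increases $\sum_BX_B$ by
at most $nI_n(\xi)$. It has no effect unless $t_\xi$ is within $nT_g$ of $[t,t+1]$.
The Poincar\'e inequality therefore gives
$\sum_B\operatorname{Var}X_B\le C_nN$. There are at most
$C/(\delta^2\tau\min|c|)$ boxes. By \eqref{eq:scaling},
\begin{equation}\label{eq:boxfluct}
 \sum_B\E|X_B-\E X_B|\le\Big(\frac{C_nN}{\delta^2\tau\min|c|}\Big)^{1/2}=o(N).
\end{equation}

Call a box \emph{selected} if it contains a point $(s,x,\theta)$ with $\theta$
between $\lambda(s-,x)$ and $\hat\jmath(s,x)$. The total volume of the selected boxes
is at most
\[
 \int_t^{t+1}\!\!\int|\lambda-\hat\jmath|\,dx\,ds
 +C\sum_{U,c}|U||c|\big(\operatorname{osc}_{U\times c}\lambda
 +\operatorname{osc}_{U\times c}\hat\jmath+\delta\big).
\]
Each unit change of $N_c$ changes $\lambda$ on $c$ by at most $(N\tau|c|)^{-1}$. The
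number of such changes in $[t,t+1]$, summed over the cells, is at most $N$ plus
twice the number of attempts, and so has mean at most $CN$. Hence
$\E\sum|U||c|\operatorname{osc}\lambda\le C\delta$. The selected volume thus has mean
at most $D+C\delta+o(1)$.

The sum that we wish to bound is at most the sum of $X_B$ over the selected boxes.
By \eqref{eq:boxmean} and \eqref{eq:boxfluct}, its mean is at most
$N(C\alpha)^{n-1}(D+C\delta)+o(N)$. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:micro}]
The bound on $\mathfrak b$ is in \eqref{eq:few}. We claim that on every window $W$
\begin{equation}\label{eq:decomp}
 \mathfrak m=\TT_1(\eta')+\sum_{n\ge2}\TT_n(\Pi^\circ)+\mathcal E,\qquad
 \E|\mathcal E|(W)\le N\big(C\alpha D+o(1)\big).
\end{equation}
Start from Lemma~\ref{lem:expansion}. The difference $\DD_1(\eta)-\TT_1(\eta')$ is
$o(N)$ by \eqref{eq:few}. For $n\ge2$, Lemma~\ref{lem:lanford} lets us replace
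$\DD_n(\eta)$ by $\TT_n(\eta)$. A tree that contributes to
$\TT_n(\eta)-\TT_n(\Pi^\circ)$ has a leaf in $\eta\triangle\Pi^\circ$, at most $nT_g$
before its root. By Lemma~\ref{lem:mismatch}, the mean total variation of
$\DD_n(\eta)-\TT_n(\Pi^\circ)$ on $W$ is at most $CnN(C\alpha)^{n-1}D+o(N)$. It is also
at most $CN(C\alpha)^{n-1}$. Summing over $n$ by dominated convergence proves
\eqref{eq:decomp}.

\emph{The one-leaf term.} Let $\psi$ be a deterministic bounded function of the root.
Then $\langle\TT_1(\eta'),\psi\rangle$ is the sum over $\eta'$ of a deterministic
function of the source, and the attempts have predictable intensity
$N\lambda M_x\le N\Lambda M_x$. So $\langle\TT_1(\eta')-NS[\lambda,f_0],\psi\rangle$ is
the final value of a martingale. Its second moment is at most
$N\langle S[\Lambda,f_0],\psi^2\rangle\le CN\langle G,\psi^2\rangle$. Take
$\psi=\varphi$, or take for $\psi$ the kernel of $R$. We obtain
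\begin{gather*}
 \E|\langle N^{-1}\TT_1(\eta')-S[\lambda,f_0](t),\varphi\rangle|^2\le C/N,\\
 \E|R(N^{-1}\TT_1(\eta')-\KK\lambda-a)(t,x)|^2\le C/(N\tau|c|).
\end{gather*}
Here and below, $R$ acts on a measure on $\RR\times\Gamma_+$ through its projection
to $\RR\times\bd$.

\emph{The other terms.} Fix $n\ge2$. Adding a source $\xi$ changes $\TT_n(\Pi^\circ)$
by a measure $\rho_\xi$ of total variation at most $I_n(\xi)$, carried by the times
in $[t_\xi,t_\xi+nT_g]$. The Poincar\'e inequality gives
$\operatorname{Var}\langle\TT_n(\Pi^\circ),\varphi\rangle\le C_nN$ on
$\{t\}\times\Omega\times\RR^3$. At the wall, we bound one factor of $|R\rho_\xi|^2$ in
$L^\infty$ and the other in $L^1$, to get
\[
 \int_t^{t+1}\!\!\int|R\rho_\xi|^2\,dx\,ds\le\frac{I_n(\xi)^2}{\tau\min|c|}\,
 e^{-(t-t_\xi-nT_g)_+/\tau}\,\mathbf 1_{t_\xi\le t+1}.
\]
The Poincar\'e inequality and Lemma~\ref{lem:trees} then give
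\[
 \loc{R\big(N^{-1}\TT_n(\Pi^\circ)-Jf^n_\eps\big)}\le C_n(N\tau\min|c|)^{-1/2}=o(1).
\]
We may again sum over $n$ by dominated convergence.

Finally,
\[
 S[\lambda,f_0]+\sum_{n\ge2}f^n_\eps=f_\eps+S[w,0],
\]
and the outgoing flux of this function is $Jf_\eps+\KK w$. With \eqref{eq:decomp}
and Lemma~\ref{lem:approx}, this proves \eqref{eq:bulk} and \eqref{eq:arrivals}.
\end{proof}

\section{Convergence of the Heat Flux}\label{sec:heat}

The heat flux is an unbounded observable carried by the wall, so
Corollary~\ref{cor:heat} does not follow directly from Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:heat}]
Take expectations in \eqref{eq:decomp} on $[t,t+1]\times\Gamma_+$. We know that
$D\to0$. By Lemma~\ref{lem:approx} and \eqref{eq:transport}, the density of
$N^{-1}\E\mathfrak m$ converges to $f$ in $L^1$, uniformly in $t$. By
\eqref{eq:few}, the mean density of successful emissions, divided by $N$, converges
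in the same sense to $jM_x$, which is the value of $f$ on $\Gamma_-$. Both densities
are at most $CG^{1/4}$, by \eqref{eq:density} and because $\lambda\le\Lambda$. So the
convergence persists after multiplication by $|v|^2$. The mean net energy delivered
to $\Sigma$ during $[t,t+1]$, divided by $N$, is therefore
\[
 \int_t^{t+1}\!\!\int_\Sigma\int\tfrac12|v|^2f\,v\cdot\nn\,dv\,dx\,ds+o(1).
\]
Now let $t\to\infty$ at fixed $N$. By \eqref{eq:stab} and the Gaussian bound on $f$,
the integral converges to the same expression with $F$. By
Proposition~\ref{prop:ergodic}, the law of the trajectory on $[t,t+1]$ converges in
total variation to the stationary one. The number of wall events in this interval
is at most $N$ plus twice a Poisson variable of fixed mean. The mean absorption and
emission measures therefore converge in total variation, and they keep their
Gaussian bounds. So the mean net energy, divided by $N$, converges to
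$q_N(\Sigma)$.
\end{proof}

\appendix

\section{Appendix: Bounds on Diagrams and Recollisions}\label{app:lanford}

We prove Lemma~\ref{lem:lanford}.

\emph{Parametrization.} A diagram can be reconstructed from its root $(t_1,z_1)$ and
from parameters $(t_k,i_k,\omega_k,v_k)$, $2\le k\le n$, with $i_k<k$. Run the
hard-sphere dynamics backward. Remove a particle when it reaches the wall, and stop
at time $0$. At time $t_k$, insert particle $k$ at
$z_k=(x_{i_k}+\eps\omega_k,v_k)$. If $(v_k-v_{i_k})\cdot\omega_k>0$, the sign is $+$
and the pair is scattered before continuing. Otherwise the sign is $-$.

The flow preserves Lebesgue measure, and $dt\,d\sigma$ and
$\eps^2|(v_k-v_{i_k})\cdot\omega_k|\,dt_k\,d\omega_k\,dv_k$ are its fluxes through the
wall and through the contact surface. So, as in Lanford's proof
\cite{CIP,GST,PS1}, the product measure on the leaves becomes the measure of the
window times
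\[
 \prod_{k=2}^n\eps^2|(v_k-v_{i_k})\cdot\omega_k|\,dt_k\,d\omega_k\,dv_k .
\]
Each leaf has intensity at most $CNG$. By conservation of energy, the product of
$G$ over the leaves equals $\prod_{k=1}^nG(z_k)$. The density of $\E|\DD_n|(\Pi)$ is
therefore at most $CN(C\alpha)^{n-1}G(z_1)H_{n-1}(z_1)$, where $H_0=1$ and
\[
 H_m(Z)=\int_0^\infty\sum_i\iint|(v_*-v_i)\cdot\omega|\,G(z_*)\,
 H_{m-1}(Z_{-s}\oplus z_*)\,d\omega\,dv_*\,ds .
\]
Here $Z_{-s}=(x_i,v_i)_i$ is the backward evolution of $Z$ with removal at the wall,
$z_*=(x_i+\eps\omega,v_*)$ ranges over the admissible insertions, and $\oplus$
includes the scattering.

\emph{A Lyapunov function.} Put
\[
 \Phi(z)=C_2\exp\big(x\cdot v+\beta e(z)/2\big),\qquad \Phi(Z)=\prod_i\Phi(z_i),
\]
with $C_2$ so large that $\Phi\ge1$ on $\overline\Omega\times\RR^3$. Then
$G\Phi\le CG^{1/4}$. The total energy is conserved. The virial $\sum x_i\cdot v_i$
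increases by $\eps|(v_i-v_k)\cdot\omega|$ in a collision between $i$ and $k$. Between
collisions it has derivative
$\sum(|v_i|^2+g\cdot x_i)\ge\sum(1+|v_i|^2)$. Removing a particle does not increase
$\Phi$. Hence
\[
 \int_0^\infty\sum_i(1+|v_i|^2)\,\Phi(Z_{-s})\,ds\le\Phi(Z),\qquad
 \Phi(Z\oplus z_*)\le\Phi(Z)\Phi(z_*).
\]
Also
$\iint|v_*-v_i|\,G(z_*)\Phi(z_*)\,d\omega\,dv_*\le C_3(1+|v_i|^2)$. Induction gives
$H_m\le C_3^m\Phi$, which proves the first assertion.

\emph{Recollisions.} Trees have the same parametrization, except that the particles
do not interact between insertions. A tree and a diagram with the same parameters
coincide unless, in the non-interacting construction, two particles come within
distance $\eps$ other than at the insertion of one next to the other. Call such
parameters \emph{bad}. For any $P\subset\Pi$, the total variation of
$\DD_n(P)-\TT_n(P)$ is at most the number of trees and diagrams in $\Pi$ with bad
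parameters.

While the set of particles is unchanged, their center of mass has acceleration $g$
and stays in the convex hull of $\Omega$. This lasts at most $T_g$. Hence a diagram,
like a tree, lasts at most $2nT_g$. On this bounded range of times the integrand is
bounded by a polynomial in the velocities times $\prod G(z_k)$. We enlarge the bad
set by ignoring the wall and the initial time, so that it no longer depends on the
time and position of the root. By dominated convergence, it suffices to show that
almost every parameter value is not bad for small $\eps$.

Pass to the freely falling frame, where flights are straight lines. The velocities
do not depend on $\eps$, and the positions differ by at most $n\eps$ from those for
$\eps=0$. Given two particles, follow each of them forward in time, passing at its
insertion to the particle next to which it was inserted. The two lines of descent
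merge at some time $t_k$. Going backward from $t_k$, they start in contact and move
apart, until one of them changes velocity at an insertion time $t_l$, $l>k$. At
every such change the new velocity is $v_l$ or one of the two scattered velocities.
Given $t_l$ and the parameters of smaller index, its law under $dv_l\,d\omega_l$ is
absolutely continuous. For $\eps=0$ the two positions at time $t_l$ are distinct, by
induction. They can meet before the next change only if the new relative velocity
is parallel to their separation, and this is a null event. So for almost every
parameter value, the distance for $\eps=0$ is bounded below from the first change
onward. Such a value is not bad for small $\eps$. \qed

\section{Appendix: Existence and Ergodicity for Fixed $N$}\label{app:ergodic}

We prove Proposition~\ref{prop:ergodic}.

By Alexander's theorem \cite{Alexander} (see also \cite[Appendix 4.A]{CIP}), the flow
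of finitely many hard spheres in $\RR^3$ is defined for all times for almost every
initial configuration. It has only isolated, binary, non-grazing collisions, and it
preserves Lebesgue measure. The same holds under gravity, by passing to the falling
frame.

Emission with an absolutely continuous law and absorption at the wall preserve the
absolute continuity of the law of the gas. So does the deletion of particles at a
fixed time or at a contact. Hence, almost surely, for every finite subset of $\Pi$
all evolutions with deletions at rational times or at contacts are well defined,
and their events occur at distinct times. This covers the evolutions in
Section~\ref{sec:collisions}. Only finitely many attempts occur in bounded time. It
follows that almost every state is regular, and so is every state with empty gas.
By the Markov property, the process remains in the set of regular states.

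Start from a regular state. Attempts occur at total rate at most $\Lambda N|\bd|$.
With probability at least $\exp(-\Lambda N^2|\bd|T_g)$ there is none before time
$NT_g$. The center of mass argument of Appendix~\ref{app:lanford} shows that, without
emissions, a sphere is absorbed at least once in every time $T_g$. So the gas is
then empty.

There are finitely many states with empty gas. Call two cells $c,c'$ adjacent if
$K$ has positive integral over $c\times c'\times\RR$. This relation is symmetric, by
time reversal, and its graph is connected, by Lemma~\ref{lem:doeblin}. With positive
probability, within time $T_g+1$ one particle moves from a given nonempty cell to a
given adjacent cell that is not full, and nothing else happens.

Such moves can transfer one particle along any simple path, from a nonempty cell to
a cell that is not full, leaving the intermediate cells unchanged. To see this,
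argue by induction on the length. Make the first move of the path first if the
second cell is not full, and make it last otherwise. Hence all states with empty gas
communicate.

Fix one of them, $o$. We have found a time $t_N$ and a number $\delta_N>0$ such that,
from every regular state, the process is at $o$ at time $t_N$ with probability at
least $\delta_N$. Doeblin's theorem gives a unique invariant probability measure and
convergence to it in total variation. \qed

\end{document}
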